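\documentclass[a4paper, 10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\sn}{\mathrm{sn}}
\newcommand{\Hv}{H_{\mathrm{van}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Geometric monodromy groups of high-dimensional hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth, sufficiently ample divisor of complex dimension $n\geq 3$ in a simply connected projective manifold, for example a hypersurface of degree at least $3$ in $\CP^{n+1}$. We determine which mapping classes of $X$ are monodromies of loops of smooth divisors. They are exactly those whose mapping torus bounds a manifold with the same normal data as $X$ and which, for even $n$, have positive spinor norm. For hypersurfaces we deduce a description of the monodromy group as an extension of an explicit isometry group by a finite group with explicit generators. This extends a theorem of Randal-Williams from $n=3$ to all $n\geq 3$.
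\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Z$ be a smooth complex projective variety of dimension $n+1$ and let $L$ be a very ample line bundle on $Z$. The sections of $L$ transverse to zero form a connected open set $\mathcal{U}\subset H^0(Z,L)$, and their zero sets are the fibers of a smooth bundle over $\mathcal U$. Fix a fiber $X$, which is a closed oriented $2n$-manifold, and write $\MCG(X)\coloneqq\pi_0\mathrm{Diff}^+(X)$. The \emph{geometric monodromy group}
\[\Mon(X)\coloneqq \mathrm{im}\bigl(\pi_1(\mathcal U)\rightarrow \MCG(X)\bigr)\]
consists of the mapping classes obtained by moving the equation of $X$ around a loop.

This group records which symmetries of the smooth manifold $X$ are produced by algebraic families. Picard--Lefschetz theory shows that it is generated by Dehn twists about vanishing cycles, but gives no criterion for a diffeomorphism to belong to it. For hypersurfaces and complete intersections the action of $\Mon(X)$ on homology was found by Beauville \cite{Bea86}. The problem of finding $\Mon(X)$ itself goes back, for curves, to a question of Donaldson \cite{Don00}, and for hypersurfaces in $\CP^4$ it was solved by Randal-Williams \cite{RW25}. To our knowledge it has been open in every dimension $n\geq 4$, already for hypersurfaces in $\CP^{n+1}$. One difficulty is that $\MCG(X)$ is not known in general, and involves the stable homotopy groups of spheres.

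In this paper we solve the problem for all $n\geq3$, when $Z$ is simply connected and $L$ is mildly positive. We do so without computing $\MCG(X)$. Our tool is the mapping torus construction that Jin \cite{Jin26}, following Kreck and Su \cite{KS25}, applies to Torelli groups of $5$-manifolds. The results are stated in \ref{results} and the proof is outlined in \ref{methods}.

\subsection{The results}\label{results}

We assume throughout:
\begin{itemize}
\item[(H)] $n\geq 3$, $Z$ is simply connected, $L$ is very ample, and at some point of $Z$ every $3$-jet is realized by a section of $L$.
\end{itemize}
The conditions on $L$ hold for the $k$-th power of any very ample bundle when $k\geq3$.

A \emph{$\xi$-structure} on a manifold $W$ is a map $p:W\rightarrow Z$ together with a stable isomorphism of real vector bundles $TW\oplus p^*L\cong p^*TZ$. In other words, it identifies the stable normal bundle of $W$ with the pullback of $\xi\coloneqq L-TZ$. Let $\Omega^\xi_*$ be the bordism groups of $\xi$-manifolds. The inclusion $X\subset Z$ and the derivative of the equation of $X$ give a $\xi$-structure $\ell$ on $X$.

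Let $\MCG(X,\ell)$ be the group of classes $f$ for which $\ell$ extends from a fiber to the whole mapping torus $X_f$. Let $I(X)\subset\Omega^\xi_{2n+1}$ be the subgroup formed by the extensions of $\ell$ to $X\times S^1$. Then $f\mapsto[X_f]$ defines a homomorphism
\[\rho:\MCG(X,\ell)\rightarrow \Omega^\xi_{2n+1}/I(X)\]
(Lemma \ref{lem:rho}). The group $\MCG(X,\ell)$ preserves $\Hv\coloneqq\ker(H_n(X)\rightarrow H_n(Z))$. For even $n$ the form $(-1)^{n/2}x\cdot y$ on $\Hv\otimes\R$ is nondegenerate by the hard Lefschetz theorem. Its \emph{spinor norm} $\sn$ is the character of the orthogonal group which sends the reflection in a vector to the sign of the square of that vector.

\begin{Thm}\label{thm:1}
Under (H) we have $\Mon(X)\subset \MCG(X,\ell)$, and
\[\Mon(X)=\begin{cases}\ker\rho, & n \text{ odd};\\ \ker\rho\cap\ker\sn, & n\text{ even}.\end{cases}\]
Thus $f$ is a monodromy if and only if $X_f$ bounds a compact $\xi$-manifold whose structure restricts to $\ell$ on a fiber and, when $n$ is even, $\sn(f)=1$.
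\end{Thm}

Diffeomorphisms supported in a disc give a homomorphism $\Theta_{2n+1}\cong\pi_0\mathrm{Diff}(D^{2n},\partial)\rightarrow\MCG(X)$ with central image. We write $bP(X)$ for the image of the finite cyclic group $bP_{2n+2}$ of \cite{KM63}.

\begin{Cor}\label{cor:index}
The group $\Mon(X)$ contains $bP(X)$. It is normal in $\MCG(X,\ell)$, and the quotient is finite abelian.
\end{Cor}

\begin{Cor}\label{cor:ci}
Let $X\subset\CP^{n+r}$ be a smooth complete intersection of dimension $n\geq3$ and multidegree $(d_1,\dots,d_r)$ with $d_r\geq3$, chosen so that the first $r-1$ equations define a smooth variety $Z$. Then the geometric monodromy group of the family of all smooth complete intersections of this multidegree is the group described in Theorem \ref{thm:1} for $(Z,\mathcal O(d_r))$.
\end{Cor}

For a hypersurface of degree $d$ in $\CP^{n+1}$ we can describe the structure of the group. If $n$ is odd, then $\pi_n(X)$ is an extension of $H_n(X)$ by $\Z/d$. It carries a unique quadratic refinement $q:\pi_n(X)\rightarrow\Z/2$ of the intersection form which equals $1$ on vanishing cycles (Lemma \ref{lem:forms}).

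\begin{Thm}\label{thm:2}
Let $X\subset\CP^{n+1}$ be a smooth hypersurface of degree $d\geq3$, with $n\geq 3$.
\begin{itemize}
\item[(1)] If $n$ is odd, there is an exact sequence
\[1\rightarrow bP(X)\rightarrow\Mon(X)\rightarrow \mathrm{Aut}_0(\pi_n(X))\rightarrow1,\]
where $\mathrm{Aut}_0$ denotes the automorphisms which preserve the intersection form and $q$ and fix $\Z/d$ pointwise.
\item[(2)] If $n$ is even, the kernel of $\Mon(X)\rightarrow\mathrm{Aut}(H_n(X))$ is generated by the squares of the Dehn twists about vanishing cycles. It contains $bP(X)$, and modulo $bP(X)$ it is a quotient of $\Hv\otimes\Z/2$. In particular it is a finite $2$-group.
\end{itemize}
\end{Thm}

In (2) the image is Beauville's group of isometries of spinor norm $1$ that fix the class of a linear section. We do not determine the order of $bP(X)$ or the image of $\rho$. Remark \ref{rmk:hitchin} shows that $\rho$ can be nonzero on classes that are topologically isotopic to the identity.

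\begin{Rmk}
Here is how these statements relate to earlier work.
\begin{itemize}
\item[(1)] Beauville's theorem rests on results of Ebeling \cite{Ebe84} and Janssen \cite{Jan83} on vanishing lattices. We use these results for the two singularities $U_{12}$ and $E_6$, and we follow Beauville in placing these singularities on a member of the linear system.
\item[(2)] For hypersurfaces in $\CP^4$ the group $\MCG(X)$ was computed by Kreck and Su \cite{KS25}. As explained by Hain \cite{Hai23}, their work implies that $\Mon(X)$ has infinite index. The case $n=3$, $d\geq4$ of Theorem \ref{thm:2} is the theorem of Randal-Williams \cite{RW25}, which is the closest predecessor of this paper. The idea of constraining monodromy by the stabilizer of a tangential structure and its abelian quotients appears there. That proof uses the computation of Kreck and Su, which is special to real dimension $6$.
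\item[(3)] For curves on toric surfaces, Salter \cite{Sal19} showed under mild hypotheses that $\Mon(X)$ has finite index in the stabilizer of a higher spin structure. Corollary \ref{cor:index} is a high-dimensional counterpart. Our method says nothing for $n\leq2$.
\end{itemize}
\end{Rmk}

\subsection{The methods}\label{methods}

In \cite{Jin26} a diffeomorphism is shown to be isotopic to the identity by filling its mapping torus with a manifold having the right normal structure. Kreck's modified surgery \cite{Kre99} turns the filling into an $h$-cobordism, and Cerf's theorem \cite{Cer70} finishes the argument. In that setting surgery is unobstructed, and Dehn twists account for all the bordism classes.

We use the same construction with these two roles exchanged. Our Dehn twists have null-bordant mapping tori, because they bound Lefschetz fibrations. On the other hand, surgery on a filling is now obstructed. We prove that, apart from the spinor norm, Lefschetz fibrations account for all the obstructions.

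We record the obstruction as a unimodular, non-symmetric form with a map to $H_{n+1}(Z,X)$. This is a version of Kreck's obstruction, modelled on the Seifert form of a singularity and on the asymmetric forms of Quinn \cite{Qui79}. The form defines an isometry of an auxiliary unimodular lattice. We factor this isometry into Picard--Lefschetz transformations and cancel it by gluing Lefschetz fibrations to the filling. What remains is a signature, or some data modulo $2$. These are removed by the relations which express the Milnor and Kervaire spheres through Dehn twists.

\subsection{Structure of the paper}

Section \ref{sec:2} introduces fillings and the map $\rho$. Section \ref{sec:3} studies the Seifert form of a filling and carries out the surgery. Section \ref{sec:4} contains the lattice theory. Theorem \ref{thm:1} and its corollaries are proved in Section \ref{sec:5}, and Theorem \ref{thm:2} in Section \ref{sec:6}.

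\section{The mapping torus construction}\label{sec:2}

\subsection{Fillings}

A \emph{marked mapping torus} is a closed $\xi$-manifold $N$ with a smooth bundle $\pi:N\rightarrow S^1$ and an identification $\pi^{-1}(1)=X$ under which the structure restricts to $\ell$. Its \emph{monodromy} is the class in $\MCG(X)$ of the return map. A \emph{filling} of $f$ is a compact $\xi$-manifold whose boundary is a marked mapping torus with monodromy $f$.

Let $W$ and $W'$ be $\xi$-manifolds, each having a marked mapping torus as a distinguished boundary component, with monodromies $f$ and $f'$. We use two operations.

The \emph{mirror image} $\overline W$ is obtained by reversing the direction of the circle and composing the stable isomorphism with a reflection of a trivial summand. The structure still restricts to $\ell$, and the monodromy is $f^{-1}$.

To form the \emph{sum} $W*W'$, take a short arc $J\subset S^1$ ending at $1$ and a short arc $J'$ starting at $1$. Glue $X\times J\subset\partial W$ to $X\times J'\subset\partial W'$ by the identity of $X$ and a direction reversing map $J\rightarrow J'$, and smooth the corners. We may assume that both structures are products near these sets. They then differ by a half turn of the normal plane of $X$, which we deform to the identity. So $W*W'$ is a $\xi$-manifold, and its new boundary component is a marked mapping torus with monodromy $f'\circ f$. The marked fiber is the common copy of $X$, and from it the positive direction leads into $\partial W$.

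\begin{Lem}\label{lem:rho}
The sets $\MCG(X,\ell)$ and $I(X)$ are groups, $\rho$ is a well-defined homomorphism, and $\ker\rho$ is the set of classes that have a filling.
\end{Lem}

\begin{proof}
Consider the pairs $(f,[N])\in\MCG(X)\times\Omega^\xi_{2n+1}$, where $N$ is a marked mapping torus with monodromy $f$. Applying the two operations to cylinders $N\times I$ shows that these pairs form a subgroup. It projects onto $\MCG(X,\ell)$ and meets $\{1\}\times\Omega^\xi_{2n+1}$ in $I(X)$. Hence modulo $I(X)$ it is the graph of a homomorphism $\rho$, and $\rho(f)=0$ exactly when $(f,0)$ belongs to the subgroup.
\end{proof}

\subsection{Lefschetz fibrations}

Put $\eps\coloneqq(-1)^n$ and
\[K\coloneqq H_{n+1}(Z,X),\qquad \lambda(x,y)\coloneqq(-1)^{n(n-1)/2}\,\partial x\cdot\partial y .\]
The form $\lambda$ is $\eps$-symmetric. A path in $\mathcal U$ from the base point to a generic point of the discriminant determines a Lefschetz thimble, an $(n+1)$-disc mapping to $Z$ and bounded by a vanishing cycle in $X$. Let $\Delta\subset K$ be the set of classes of all oriented thimbles. For $\delta\in\Delta$ we have $\lambda(\delta,\delta)=1+\eps$, and we set
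\[T_\delta(x)\coloneqq x-\lambda(x,\delta)\delta .\]
The following facts are classical; see \cite{Lam81}.

\begin{Prop}[Lefschetz]\label{prop:lefschetz}\leavevmode
\begin{itemize}
\item[(1)] $X$ is simply connected and $(Z,X)$ is $n$-connected. Hence $K\cong\pi_{n+1}(Z,X)$.
\item[(2)] The thimbles of a Lefschetz pencil generate $K$.
\item[(3)] The group $\pi_1(\mathcal U)$ is generated by meridians of the discriminant. The meridian belonging to a thimble $\delta$ acts on $X$ by a Dehn twist and on $K$ by $T_\delta^{\pm1}$.
\item[(4)] The group generated by all $T_\delta$ preserves $\Delta$ and is transitive on $\Delta/\pm1$.
\end{itemize}
\end{Prop}

Parts (2)--(4) are often stated after applying $\partial$, but their proofs give the relative versions. For (2), excision embeds the quotient of $K$ by the thimbles in $H_{n-1}(X,Y)=0$, where $Y$ is the base locus of the pencil. For (3), the tube swept out by $\partial x$ along the meridian is $\pm\lambda(x,\delta)$ times the thimble. Part (4) follows from (3) and the irreducibility of the discriminant.

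For each $\delta\in\Delta$ choose a path defining it. Thicken the path to a disc of sections $(\sigma_t)_{t\in D^2}$ which has the base point on its boundary and meets the discriminant once, holomorphically and transversally. Then
\[W_\delta\coloneqq\{(t,z)\in D^2\times Z \mid \sigma_t(z)=0\}\]
has normal bundle $L$ in $D^2\times Z$. So it is a filling of the corresponding Dehn twist $\tau_\delta\in\Mon(X)$. Up to homotopy $W_\delta$ is $X$ with the thimble attached. Together with Lemma \ref{lem:rho} and Proposition \ref{prop:lefschetz}(3) this gives one inclusion of Theorem \ref{thm:1}.

\begin{Cor}\label{cor:necessary}
We have $\Mon(X)\subset\ker\rho$, and for even $n$ also $\Mon(X)\subset\ker\sn$.
\end{Cor}

\section{The Seifert form of a filling}\label{sec:3}

\subsection{Seifert data}

Call a filling $W$ \emph{reduced} if $(W,X)$ is $n$-connected. Put $V\coloneqq H_{n+1}(W,X)\cong\pi_{n+1}(W,X)$ and let $\varphi:V\rightarrow K$ be induced by $p$. The fillings $W_\delta$ are reduced, and so are sums and mirror images of reduced fillings. For any filling, surgery below the middle dimension in the interior makes $p$ an $(n+1)$-connected map \cite[Corollary 1]{Kre99}. Therefore \emph{every $f\in\ker\rho$ has a reduced filling with $\varphi$ surjective}.

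Let $W$ be reduced, and let $r_\theta$ be a flow on $W$ which on $\partial W$ covers the rotation of the circle. Cutting $\partial W$ into two copies of $X\times I$, duality gives
\begin{equation}\label{eq:duality}
H_i(W,X)\cong H^{2n+2-i}(W,r_\pi X)\cong H^{2n+2-i}(W,X).
\end{equation}
So $H_*(W,X)$ is free and concentrated in degree $n+1$. For $u,v\in V$ and $0<\theta<2\pi$ the intersection number $u\cdot r_\theta v$ is defined and independent of $\theta$, and it gives a unimodular pairing. Moving $\partial v$ across the fiber $X$ changes the intersection number by $\pm\partial u\cdot\partial v$. Hence there is a sign $\kappa$, depending only on $n$, with $\kappa(u\cdot r_\theta v-u\cdot r_{-\theta}v)=\lambda(\varphi u,\varphi v)$. The \emph{Seifert form} of $W$ is
\[s(u,v)\coloneqq\kappa\,u\cdot r_\theta v .\]
Since $\kappa\, u\cdot r_{-\theta}v=\kappa\, r_\theta u\cdot v=-\eps s(v,u)$, we have
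\begin{equation}\label{eq:seifert}
s(u,v)+\eps s(v,u)=\lambda(\varphi u,\varphi v).
\end{equation}

Let $S(W)\coloneqq\ker(\pi_{n+1}(W)\rightarrow\pi_{n+1}(Z))$. The homotopy sequence of the triple $(Z,W,X)$ shows that $S(W)$ maps onto $\ker\varphi$. By the Whitney trick the elements of $S(W)$ are represented by embedded spheres, and these have stably trivial normal bundles.

A \emph{quadratic module} is a finitely generated abelian group $A$ with an $\eps$-symmetric form $\lambda:A\times A\rightarrow\Z$ and a function $q:A\rightarrow\Z/(1-\eps)\Z$ such that $q(x+y)=q(x)+q(y)+\lambda(x,y)$. For $\eps=1$ we also require $\lambda(x,x)=2q(x)$. It is a \emph{lattice} if $A$ is free. Isometries are required to preserve $\lambda$ and $q$. The formula for $T_\delta$ defines an isometry whenever $q(\delta)=1$.

\begin{Lem}\label{lem:forms}\leavevmode
\begin{itemize}
\item[(1)] The Seifert form of $\overline W$ is $(u,v)\mapsto\eps s(v,u)$. The sum $W*W'$ has module $V\oplus V'$, map $\varphi+\varphi'$, and Seifert form
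\begin{equation}\label{eq:sum}
\bigl((u,u'),(v,v')\bigr)\mapsto s(u,v)+\lambda(\varphi u,\varphi'v')+s'(u',v').
\end{equation}
\item[(2)] There is a unique $q$ making $(K,\lambda,q)$ a quadratic module such that $q(\varphi v)\equiv s(v,v)$ for every reduced filling. It equals $1$ on $\Delta$.
\end{itemize}
\end{Lem}

\begin{proof}
(1) Passing to $\overline W$ reverses both the orientation and the flow, which gives the first claim. The module of the sum is given by the Mayer--Vietoris sequence. A small positive push moves cycles in $W$ off $W'$, and a small negative push moves cycles in $W'$ off $W$. So the form restricts to $s$ and $s'$ and vanishes on $V'\times V$. The remaining block is determined by \eqref{eq:seifert}.

(2) For even $n$, equation \eqref{eq:seifert} gives $2s(v,v)=\lambda(\varphi v,\varphi v)$. Let $n$ be odd. A stably trivial $(n+1)$-plane bundle over $S^{n+1}$ has even Euler number, so $s(u,u)$ is even for $u\in\ker\varphi$. If $\varphi v=\varphi'v'$ for two reduced fillings, we apply this to $(v,-v')$ in their sum and get $s(v,v)\equiv s'(v',v') \bmod 2$. So in both cases $q$ is well defined. A filling with surjective $\varphi$ shows that it is defined on all of $K$ and, by \eqref{eq:seifert}, that it is quadratic. Finally $W_\delta$ has $V=\Z$, so its form is $\langle\pm1\rangle$, with sign $+$ if $n$ is even.
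\end{proof}

For odd $n$ we replace $W_\delta$ and $\tau_\delta$ by $\overline{W_\delta}$ and $\tau_\delta^{-1}$ if necessary. From now on, then, $W_\delta$ has form $\langle1\rangle$ and $\overline{W_\delta}$ has form $\langle\eps\rangle$.

A \emph{Seifert datum} over a quadratic module $A$ is a triple $D=(V,s,\varphi)$. Here $V$ is free of finite rank, $s$ is a unimodular bilinear form on $V$, and $\varphi:V\rightarrow A$ is a homomorphism satisfying \eqref{eq:seifert} and $q(\varphi v)\equiv s(v,v)$. Sums $D*D'$ are defined by \eqref{eq:sum}. For $x\in A$ define $w_x\in V$ and $T_D(x)\in A$ by
\[s(w_x,v)=\lambda(x,\varphi v)\quad\text{for all }v\in V,\qquad T_D(x)\coloneqq x-\varphi(w_x).\]
The data of $W_\delta$ and $\overline{W_\delta}$ give $T_\delta$ and $T_\delta^{-1}$.

\begin{Lem}\label{lem:T}
The map $T_D$ preserves $\lambda$ and $q$, and $T_{D*D'}=T_{D'}T_D$. If $D$ is the datum of a reduced filling of $f$ with $\varphi$ surjective, then $\partial\circ T_D=f_*\circ\partial$, where $\partial:K\rightarrow\pi_n(X)$ is the boundary map.
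\end{Lem}

\begin{proof}
We have $q(T_Dx)=q(x)-\lambda(x,\varphi w_x)+s(w_x,w_x)=q(x)$. Expanding $\lambda(T_Dx,T_Dy)$ with \eqref{eq:seifert} gives $\lambda(x,y)$ in the same way. By \eqref{eq:sum}, the vector attached to $x$ in $D*D'$ is $(w_x,w'_{T_Dx})$, which gives the product formula.

For the last claim let $h\coloneqq r_{2\pi}$. This is a self-map of $(W,X)$ restricting to $f$ on $X$. From $r_{2\pi-\theta}=r_{-\theta}h$ we get $s(u,v)=-\eps s(hv,u)$. Hence $s(v-hv,u)=\lambda(\varphi v,\varphi u)$, that is, $v-hv=w_{\varphi v}$. So $\varphi h=T_D\varphi$, and we apply $\partial$.
\end{proof}

For $R\subset V$ put $R^\perp\coloneqq\{v\mid s(R,v)=0\}$. A \emph{reduction} of $D$ is a direct summand $R\subset V$ with $R\subset R^\perp\subset\ker\varphi$. By \eqref{eq:seifert} the left and right annihilators of such an $R$ agree, and $s$ induces a unimodular $(-\eps)$-symmetric form on the \emph{core} $R^\perp/R$. For odd $n$ the core is even.

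\begin{Lem}\label{lem:reduction}
If $D$ is a datum over a nondegenerate lattice $A$ and $T_D=1$, then $D$ has a reduction with $R^\perp=\ker\varphi$.
\end{Lem}

\begin{proof}
Let $R$ be the saturation of $\{w_x\mid x\in A\}$. Since $T_D=1$ and $A$ is free, $R\subset\ker\varphi$. Since $A$ is nondegenerate, $R^\perp=\{v\mid\lambda(A,\varphi v)=0\}=\ker\varphi$.
\end{proof}

\subsection{Surgery on a filling}

The stably trivial $(n+1)$-plane bundles over $S^{n+1}$ form a cyclic group generated by $TS^{n+1}$. For odd $n$ they are detected by the Euler number. For $n=6$ the group is zero, and for the other even $n\geq4$ it is $\Z/2$. In this last case let $\mu(x)\in\Z/2$ be the normal bundle of an embedded sphere representing $x\in S(W)$. Homotopic immersions become regularly homotopic after adding local double points, and each double point changes the normal bundle by $TS^{n+1}$. Hence $\mu$ is well defined and
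\[\mu(x+y)=\mu(x)+\mu(y)+x\cdot y\]
(see \cite[Chapter 5]{Wal99}). For odd $n$ and for $n=6$ we put $\mu\coloneqq0$. In all cases an embedded representative of $x$ has trivial normal bundle if $x\cdot x=0$ and $\mu(x)=0$.

\begin{Prop}\label{prop:surgery}
Let $W$ be a reduced filling of $f$. Suppose that its datum has a reduction $R$, and that the inclusion of $R$ lifts to a homomorphism $\iota:R\rightarrow S(W)$ with $\mu\iota=0$. Then $f\in bP(X)$. If the core has signature $\pm8$, or has Arf invariant $1$ with respect to $\mu$ and an extension of $\iota$ to $R^\perp$, then $f$ generates $bP(X)$.
\end{Prop}

\begin{proof}
First suppose $R=R^\perp$. A basis of $\iota(R)$ is represented by disjoint embedded spheres with trivial normal bundles. Let $W_0$ be their exterior and let $W'$ be the result of surgery on them. Intersection with the spheres gives a map $V\rightarrow R^*$ which is onto and has kernel $R^\perp=R$. Hence $H_i(W_0,X)=0$ for $i\leq n$ and $H_{n+1}(W_0,X)=R$. The new $(n+2)$-cells kill $R$, so $H_i(W',X)=0$ for $i\leq n+1$. By \eqref{eq:duality} this holds for all $i$. Also $W'$ is simply connected.

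Divide the circle into four arcs. Then $W'$ is an $h$-cobordism between two copies of $X\times I$, with product sides. The $h$-cobordism theorem gives a diffeomorphism $W'\cong X\times I\times I$ which is standard on three faces. On the fourth face it is a pseudoisotopy between $f$ and the identity. Since $X$ is simply connected of dimension at least $6$, Cerf's theorem \cite{Cer70} gives $f=1$.

In general extend $\iota$ to $R^\perp$. Then $\mu\iota$ descends to the core $C$. By plumbing, take an $n$-connected parallelizable $(2n+2)$-manifold $Q$ with $H_{n+1}(Q)=C$, with the opposite intersection form and the same $\mu$. Its boundary $\Sigma$ lies in $bP_{2n+2}$, and is a generator in the two cases named \cite{KM63}. Form the boundary connected sum of $W$ and $Q$ away from $X$. Its boundary is $X_f\#\Sigma\cong X_{g\circ f}$, where $g\in bP(X)$ is the image of $\pm\Sigma$. So it is a reduced filling of $g\circ f$, with module $V\oplus C$. The subgroup $\{(v,[v])\mid v\in R^\perp\}$ is a reduction equal to its own annihilator, and $\mu$ vanishes on the lifts $\iota v+[v]$. By the first case $g\circ f=1$.
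\end{proof}

\subsection{Homotopy spheres and squares of Dehn twists}

In $W_\delta*W_\delta$ the two thimbles $v_1,v_2$ form an embedded sphere of class $v_1-v_2$. It folds onto a disc in $Z$, so it lies in $S(W_\delta*W_\delta)$. The normal bundle of a thimble is $\sqrt{-1}$ times its tangent bundle. Along the boundary it is the sum of the normal bundle of the vanishing cycle in $X$ and a direction in the base. The two copies are glued by $1$ on the first summand and by $-1$ on the second. So the sphere has normal bundle $TS^{n+1}$, and
\begin{equation}\label{eq:matching}
\mu(v_1-v_2)=1\qquad\text{for even }n\neq6 .
\end{equation}

The relations in the next proof are essentially known; for the second see \cite{KRW23}. We derive them in the form we need.

\begin{Lem}\label{lem:bP}
We have $bP(X)\subset\Mon(X)$. For even $n$ the group $bP(X)$ is generated by $\tau_\delta^4$, for any $\delta\in\Delta$.
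\end{Lem}

\begin{proof}
Let $n$ be odd. There are $a,b\in\Delta$ with $\lambda(a,b)=1$, by Lemma \ref{lem:singularity} below. Take the sum of six copies of $W_a*W_b$, with thimbles $v_1,\dots,v_{12}$. Its datum is defined over the unimodular plane spanned by $a$ and $b$, on which $(T_bT_a)^6=1$. By Lemma \ref{lem:reduction} it has a reduction with $R^\perp=\ker\varphi$ of rank $10$. So the core is even and unimodular of rank $8$. By \eqref{eq:sum} the vectors $v_1,v_3,\dots,v_{11}$ are orthonormal, and their differences span a positive definite sublattice of rank $5$ in $\ker\varphi$. The signature of the core is divisible by $8$, so it equals $8$. Hence $(\tau_b\tau_a)^6$ generates $bP(X)$.

Let $n$ be even. In the sum of four copies of $W_\delta$ put $u_i\coloneqq v_i-v_{i+1}$ for $i=1,2,3$. By \eqref{eq:sum} we have $s(u_1,u_3)=0$, and $s(u_1+u_3,v_j)=1$ for all $j$. So $R=\Z(u_1+u_3)$ is a reduction, and $u_1,u_2$ form a basis of its core. If $n\neq6$, then \eqref{eq:matching} gives $\mu(u_1+u_3)=0$ and Arf invariant $1$, so $\tau_\delta^4$ generates $bP(X)$. If $n=6$, then $\tau_\delta^4\in bP(X)$ and $bP_{14}=0$.
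\end{proof}

\begin{Lem}\label{lem:squares}
Let $n$ be even.
\begin{itemize}
\item[(1)] If $f$ has a reduced filling whose datum has a reduction, then $f$ lies in the group generated by the $\tau_\delta^2$.
\item[(2)] If $\sum\pm\delta_i=0$ in $K$, with $\delta_i\in\Delta$, then $\prod\tau_{\delta_i}^2\in bP(X)$.
\end{itemize}
\end{Lem}

\begin{proof}
The filling $W_\delta*W_\delta$ has the reduction $\Z(v_1-v_2)$, and direct sums of reductions are reductions. So for $n=6$ both claims follow from Proposition \ref{prop:surgery}. Let $n\neq6$.

In (1) the core is skew-symmetric and unimodular, so it has a Lagrangian. Its preimage is a reduction $U$ with $U=U^\perp$. Choose a lift $\iota:U\rightarrow S(W)$. Then $\mu\iota$ is linear, so there is $w\in V$ with
\[\mu(\iota u)\equiv s(u,w)\bmod 2\qquad\text{for all }u\in U.\]
By \eqref{eq:sum}, such triples $(U,\iota,w)$ can be added when fillings are summed. For $W_\delta*W_\delta$ we may take $U=\Z(v_1-v_2)$ and $w=\pm v_1$, by \eqref{eq:matching}.

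Choose $\delta_1,\dots,\delta_r\in\Delta$, with $r\geq1$, such that $\varphi(w)+\sum\pm\delta_i=0$, and add the fillings $W_{\delta_i}*W_{\delta_i}$. For the new triple, $\varphi(w)=0$ and $s(\,\cdot\,,w):U\rightarrow\Z$ is onto. The kernel $R$ of this map satisfies $R^\perp=U\oplus\Z w\subset\ker\varphi$ and $\mu\iota(R)=0$. Proposition \ref{prop:surgery} gives $\tau_{\delta_r}^2\cdots\tau_{\delta_1}^2f\in bP(X)$. With Lemma \ref{lem:bP} this proves (1). The same argument for $W=X\times D^2$ proves (2).
\end{proof}

\section{Isometries generated by thimbles}\label{sec:4}

The method of this section, based on Eichler transformations, is that of Ebeling \cite{Ebe84}. We need to control isometries on a unimodular lattice containing the given one, in both parities, so we include the proofs. For $\eps=-1$ every isometry is said to have spinor norm $1$. A superscript $+$ denotes the subgroup of spinor norm $1$.

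\subsection{Eichler transformations}

Let $P=H_1\oplus H_2$ be the sum of two hyperbolic planes, where $H_i$ has a basis $e_i,f_i$ with $q(e_i)=q(f_i)=0$ and $\lambda(e_i,f_i)=1$. Let $A$ be a lattice containing $P$. We let $O(P)$ act on $A=P\oplus P^\perp$ by the identity on $P^\perp$. Given $e,k\in A$ and $c\in\Z$ with $q(e)=0$, $\lambda(e,k)=0$ and $c\equiv q(k)$, put
\[E(e,k,c)(x)\coloneqq x+\lambda(x,e)k-\bigl(\eps\lambda(x,k)+c\lambda(x,e)\bigr)e .\]
This is a unipotent isometry, and
\begin{equation}\label{eq:eichler}
E(e,k,c)\,E(e,k',c')=E\bigl(e,\,k+k',\,c+c'+\eps\lambda(k',k)\bigr).
\end{equation}
For a sublattice $\Lambda$ with $P\subset\Lambda\subset A$, let $E(\Lambda)$ be the group generated by $O^+(P)$ and all $E(e_1,k,c)$ with $k\in\Lambda\cap H_1^\perp$. It also contains the maps $E(f_1,k,c)$, because $T_{e_1+f_1}\in O^+(P)$ sends $e_1$ to $-f_1$.

\begin{Lem}\label{lem:eichler}\leavevmode
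\begin{itemize}
\item[(1)] Every vector of $P$ is moved into $H_2$ by some element of $O^+(P)$.
\item[(2)] Let $x,y\in A$ satisfy $x-y\in\Lambda$, $q(x)=q(y)$ and $\lambda(x,\Lambda)=\lambda(y,\Lambda)=\Z$. Then $x$ and $y$ lie in the same orbit of $E(\Lambda)$.
\end{itemize}
\end{Lem}

\begin{proof}
(1) For $\eps=1$ identify $(P,q)$ with the integral $2\times2$ matrices and the determinant, so that $H_2$ consists of the diagonal matrices. The group $\mathrm{SL}_2(\Z)\times\mathrm{SL}_2(\Z)$ acts through $O^+(P)$ and diagonalizes every matrix.

For $\eps=-1$ it suffices to treat a primitive vector $x$. Choose $y$ with $\lambda(x,y)=1$. If the plane spanned by $x$ and $y$ has Arf invariant $1$, then so has its complement, and we add to $y$ a vector of the complement with $q=1$. Now the plane and its complement both have Arf invariant $0$, so both are hyperbolic.

(2) The hypotheses are preserved when $x$ or $y$ is moved by $E(\Lambda)$. By (1) we may assume $x\perp H_1$. Choose $k\in\Lambda\cap H_1^\perp$ with $\lambda(x,k)=-1$. After applying $E(f_1,k,c)$ we have $\lambda(x,e_1)=1$. We arrange $\lambda(y,e_1)=1$ in the same way. Now $y-x\in k+\Z e_1$ for some new $k\in\Lambda\cap H_1^\perp$, and so $E(e_1,k,c)x=y+te_1$ for some $t$. Comparing the values of $q$ gives $t\in(1-\eps)\Z$. Hence $E(e_1,0,t)$ is defined, and it sends $y+te_1$ to $y$.
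\end{proof}

Now let $A$ be unimodular. For a direct summand $\Lambda\subset A$ put
\[G(\Lambda)\coloneqq\{g\in O(A)\mid (g-1)A\subset\Lambda\}.\]
Equivalently, $G(\Lambda)$ is the group of isometries fixing $\Lambda^\perp$ pointwise.

\begin{Lem}\label{lem:generation}
Let $\Lambda$ be a direct summand of $A$ containing $P$.
\begin{itemize}
\item[(1)] $G^+(\Lambda)=E(\Lambda)$.
\item[(2)] Suppose $\Lambda'=\Lambda\oplus\Z\delta$ is also a direct summand, where $q(\delta)=1$ and $\lambda(\delta,\Lambda)=\Z$. Then $G^+(\Lambda')$ is generated by $G^+(\Lambda)$ and $T_\delta$.
\end{itemize}
\end{Lem}

\begin{proof}
(1) Clearly $E(\Lambda)\subset G^+(\Lambda)$, with equality for $\Lambda=P$. We use induction on the rank. If $\Lambda\neq P$, unimodularity gives $x\in P^\perp$ with $\lambda(x,\Lambda)=\Z$. Let $g\in G^+(\Lambda)$. Lemma \ref{lem:eichler}(2) applies to $x$ and $gx$, so after multiplying $g$ by an element of $E(\Lambda)$ we have $gx=x$. Then $g\in G^+(\Lambda\cap x^\perp)$, and $\Lambda\cap x^\perp$ is a summand of smaller rank containing $P$.

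(2) Let $\Gamma\subset G^+(\Lambda')$ be the group generated by $G^+(\Lambda)$ and $T_\delta$. Let $\delta_0$ be the component of $\delta$ in $P^\perp$, and choose $t$ so that $\delta'\coloneqq\delta_0+e_2+tf_2$ has $q(\delta')=1$. By Lemma \ref{lem:eichler}(2), both $\delta'$ and $\delta'+e_1$ lie in the $E(\Lambda)$-orbit of $\delta$. Therefore $\Gamma$ contains
\[T_{\delta'}^{-1}\,T_{\delta'+e_1}=E(e_1,\eps\delta',1).\]
Since $\Lambda'\cap H_1^\perp=(\Lambda\cap H_1^\perp)\oplus\Z\delta'$, formula \eqref{eq:eichler} gives $E(\Lambda')\subset\Gamma$. Now apply (1).
\end{proof}

\subsection{A free cover of $K$}

Let $M$ be the Milnor lattice of the singularity
\begin{align*}
E_6&:\ z_0^3+z_1^4+z_2^2+z_3^2+\dots+z_n^2 &&\text{if $n$ is odd},\\
U_{12}&:\ z_0^3+z_1^4+z_2^2+z_3^3+z_4^2+\dots+z_n^2 &&\text{if $n$ is even}.
\end{align*}
We normalize $\lambda$ on $M$ by the same sign as before, and take $q=1$ on vanishing cycles. Call two vectors \emph{adjacent} if their product under $\lambda$ is $\pm1$. Both singularities are sums of powers of the variables. The resulting tensor product basis $b_1,\dots,b_m$ of $M$ is distinguished and is connected under adjacency \cite[\S2]{AGV88}. We use the following result; see \cite{Ebe84} for $U_{12}$, \cite{Waj80, Jan83} for $E_6$, and \cite{Bea86} for both.

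\begin{Thm}[Ebeling, Wajnryb, Janssen]\label{thm:EJ}
The lattice $M$ is nondegenerate and contains $P$. The group $\Gamma_M$ generated by $T_{b_1},\dots,T_{b_m}$ consists of all isometries of $(M,\lambda,q)$ that have spinor norm $1$ and act trivially on $M^*/M$.
\end{Thm}

\begin{Lem}\label{lem:singularity}
There is an isometric embedding $M\subset K$ with $b_1,\dots,b_m\in\Delta$. Moreover $\Delta$ is connected under adjacency.
\end{Lem}

\begin{proof}
Choose coordinates centered at the point given by (H), and trivialize $L$ there by a global section $\sigma_\infty$. In the polynomial above replace $z_1^4$ by $\beta z_1^2z_2$. The result is the $3$-jet of a section $\sigma$, which we may take to depend affinely on $\beta\in\mathbb C$. The coefficient $\gamma$ of $z_1^4$ in $\sigma$ is then affine in $\beta$, so we can arrange $\beta^2\neq4\gamma$.

Give each variable the weight it has in the original polynomial. All monomials of degree at least $4$ other than $z_1^4$ have weight greater than $1$. Completing the square in $z_2$ shows that $\sigma$ is semi-quasihomogeneous with principal part $E_6$ or $U_{12}$. So it has the same Milnor lattice and the same distinguished bases.

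Perturb $\sigma$ and $\sigma_\infty$ so that they span a Lefschetz pencil. Near the chosen point their ratio is a morsification of the singularity. Paths defining $b_1,\dots,b_m$ can be chosen to miss the other critical values of the pencil. They then define thimbles for a smooth member, which we transport to $X$. This gives an isometric map $M\rightarrow K$, which is injective because $M$ is nondegenerate.

Let $\Delta_0$ be the component of $\Delta$ under adjacency that contains the $b_i$. Note that $\Delta_0=-\Delta_0$. Each $T_\delta$ permutes the components, so it preserves $\Delta_0$ as soon as it sends one element of $\Delta_0$ into $\Delta_0$. Since $T_{b_i}b_i=\pm b_i$, the group $\Gamma_M$ preserves $\Delta_0\cap M$. By Theorem \ref{thm:EJ} it contains $E(M)$. So by Lemma \ref{lem:eichler}(2), $\Delta_0$ contains the $O^+(P)$-orbit of $e_1+f_1$.

Now let $\delta\in\Delta$ be arbitrary. Applying Lemma \ref{lem:eichler}(1) to the projection of $\delta$ to $P$, we find a vector of that orbit orthogonal to $\delta$. It is fixed by $T_\delta$, so $T_\delta$ preserves $\Delta_0$. Proposition \ref{prop:lefschetz}(4) gives $\Delta_0=\Delta$.
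\end{proof}

By this lemma and Proposition \ref{prop:lefschetz}(2), we can extend $b_1,\dots,b_m$ to a sequence $b_1,\dots,b_N$ in $\Delta$ which generates $K$ and in which each new term is adjacent to an earlier one. Let $F$ be the free abelian group on symbols $\tilde b_1,\dots,\tilde b_N$, with $\lambda$ and $q$ pulled back along the surjection $F\rightarrow K$. Embed $F$ in the unimodular lattice
\[A\coloneqq F\oplus F^*,\qquad \lambda(\alpha,x)=\alpha(x),\quad\lambda(\alpha,\alpha')=0,\quad q(\alpha)=0\qquad(x\in F,\ \alpha,\alpha'\in F^*).\]
The kernel of $F\rightarrow K$ lies in $F^\perp$, so every element of $G(F)$ induces an isometry of $K$.

\begin{Prop}\label{prop:cover}
The group $G^+(F)$ is generated by $T_{\tilde b_1},\dots,T_{\tilde b_N}$. For even $n$, the spinor norm of $g\in G(F)$ equals that of the isometry it induces on $\Hv\otimes\R$.
\end{Prop}

\begin{proof}
The first $m$ basis vectors span a copy of $M$ in $A$. An element of $G^+(M)$ is determined by its restriction to $M$, since $M\oplus M^\perp$ has finite index in $A$. This restriction has spinor norm $1$ and acts trivially on $M^*/M\cong A/(M\oplus M^\perp)$. By Theorem \ref{thm:EJ}, $G^+(M)$ is generated by the first $m$ transformations. We then adjoin the other basis vectors one at a time, using Lemma \ref{lem:generation}(2).

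For the second claim we work over $\R$. Let $F_0=F\cap F^\perp$, so that $F/F_0=\Hv\otimes\R$. The map $g$ fixes the isotropic subspace $F_0$ pointwise. Up to a unipotent factor it is therefore the sum of an identity map and its action on $F_0^\perp/F_0=F/F_0\oplus F^\perp/F_0$. On the last summand it acts trivially.
\end{proof}

\section{The monodromy group}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{thm:1}]
One inclusion is Corollary \ref{cor:necessary}. Conversely let $f\in\ker\rho$, with $\sn(f)=1$ if $n$ is even. Choose a reduced filling $W$ of $f$ with $\varphi$ surjective. Since $V$ is free, $\varphi$ lifts to $\tilde\varphi:V\rightarrow F$. Then $D=(V,s,\tilde\varphi)$ is a datum over $A$, and $T_D\in G(F)$. By Lemma \ref{lem:T}, $T_D$ induces $f_*$ on $\Hv$. So by Proposition \ref{prop:cover}, $T_D$ lies in $G^+(F)$, and $T_D^{-1}$ is a word in the $T_{\tilde b_i}^{\pm1}$.

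Add to $W$ the corresponding sequence of fillings $W_{b_i}$ and $\overline{W_{b_i}}$, and lift their thimbles to the vectors $\tilde b_i$. We obtain a reduced filling of $g\circ f$, for some $g\in\Mon(X)$, and by Lemma \ref{lem:T} its lifted datum $D'$ has $T_{D'}=1$ on $A$. Lemma \ref{lem:reduction} gives a reduction of $D'$. Since the kernel of a lift is contained in the kernel of the map it lifts, this is also a reduction of the datum over $K$.

If $n$ is odd, Proposition \ref{prop:surgery} and Lemma \ref{lem:bP} give $g\circ f\in bP(X)\subset\Mon(X)$. If $n$ is even, Lemma \ref{lem:squares}(1) gives $g\circ f\in\Mon(X)$. In both cases $f\in\Mon(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:index}]
The first claim is Lemma \ref{lem:bP}. By the Pontryagin--Thom theorem $\Omega^\xi_{2n+1}$ is finitely generated, and rationally it is $H_{2n+1}(Z;\mathbb Q)\cong H^1(Z;\mathbb Q)=0$. So Theorem \ref{thm:1} exhibits $\Mon(X)$ as the kernel of a homomorphism to a finite abelian group.
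\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ci}]
The variety $Z$ is simply connected and $(\CP^{n+r},Z)$ is $(n+1)$-connected, by the Lefschetz theorem. It suffices to show that the monodromy $f$ of a loop of $r$-tuples of equations satisfies the conditions of Theorem \ref{thm:1}. For even $n$ it acts on homology by a product of Picard--Lefschetz reflections \cite{Bea86}, so $\sn(f)=1$.

Extend the loop to a generic smooth disc in the vector space of all $r$-tuples. By transversality its zero set is a manifold $W\subset D^2\times\CP^{n+r}$ with boundary $X_f$ and with stable normal bundle pulled back from $\bigoplus\mathcal O(d_i)-T\CP^{n+r}$. After surgery $(W,X)$ is $n$-connected. By \eqref{eq:duality}, $W$ is then obtained from $X$, up to homotopy, by attaching $(n+1)$-cells. Hence the map $W\rightarrow\CP^{n+r}$ deforms into $Z$ relative to $X$. The virtual bundle above restricts to $\xi$ on $Z$, so $W$ is a filling of $f$.
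\end{proof}

\begin{Rmk}\label{rmk:hitchin}
The condition $\rho(f)=0$ cannot be dropped. Let $X\subset\CP^{n+1}$ have even degree $d\geq4$, with $n$ divisible by $4$. Then $\xi$ is spin, so every filling is spin. Let $g$ be supported in a disc and correspond to a homotopy $(2n+1)$-sphere $\Sigma$ with nonzero $\alpha$-invariant \cite{Hit74}. Then $g\in\MCG(X,\ell)$, since $\Sigma$ is stably parallelizable, and $g$ is topologically isotopic to the identity. By Riemann--Roch and Serre duality,
\[\hat A(X)=2\chi\bigl(\CP^{n+1},\mathcal O((d-n-2)/2)\bigr)\]
is even. So both spin structures on $X_g=(X\times S^1)\#\Sigma$ have nonzero $\alpha$-invariant. Hence $\rho(g)\neq0$, and $g$ is not a monodromy.
\end{Rmk}

\section{Hypersurfaces in projective space}\label{sec:6}

In this section $Z=\CP^{n+1}$ and $L=\mathcal O(d)$ with $d\geq3$. Since $\pi_n(Z)=\pi_{n+1}(Z)=0$, the boundary map identifies $K$ with $\pi_n(X)$. For even $n$ the homology sequence of $(Z,X)$ gives $K=\Hv$, a nondegenerate lattice. For odd $n$ it gives
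\[0\rightarrow\Z/d\rightarrow K\rightarrow H_n(X)\rightarrow0,\]
where $\Z/d$ is the cokernel of $H_{n+1}(X)\rightarrow H_{n+1}(Z)=\Z$, and $H_n(X)$ is free and unimodular.

\begin{proof}[Proof of Theorem \ref{thm:2}(2)]
Squares of Dehn twists act trivially on $H_n(X)$. Conversely let $f\in\Mon(X)$ act trivially, and take a reduced filling with $\varphi$ surjective. Its datum $D$ has $T_D=1$ by Lemma \ref{lem:T}. By Lemmas \ref{lem:reduction} and \ref{lem:squares}(1), $f$ lies in the group generated by the $\tau_\delta^2$. By Lemma \ref{lem:bP} this group contains $bP(X)$, and each $\tau_\delta^2$ has order at most $2$ modulo $bP(X)$. By Lemma \ref{lem:squares}(2), $\delta\mapsto\tau_\delta^2$ then extends to a homomorphism from $K\otimes\Z/2$ onto the quotient. Finally $bP_{2n+2}$ has order at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}(1)]
\emph{The image.} The maps $T_\delta$ lie in $\mathrm{Aut}_0(K)$. By Proposition \ref{prop:cover} it suffices to show that every $g\in\mathrm{Aut}_0(K)$ is induced by an element of $G(F)$. Choose $\Lambda\subset F$ mapping isomorphically onto $H_n(X)$. It is unimodular, so $O(\Lambda)\subset G(F)$.

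If $q$ vanishes on $\Z/d$, then $g$ acts on $H_n(X)$ as an element of $O(\Lambda)$. Otherwise every element of $H_n(X)$ has a lift $x\in F$ with $q(x)=1$. Then $T_x\in G(F)$, and these transvections generate the symplectic group of $H_n(X)$. In either case we may assume that $g$ acts trivially on $H_n(X)$.

Now $g-1$ is a homomorphism from $H_n(X)$ to the kernel of the linear map $q|_{\Z/d}$. Let $\eta\in F$ lift a generator of this kernel. Then $g$ is induced by $x\mapsto x+\lambda(x,k)\eta$ for some $k\in\Lambda$. This is the restriction to $F$ of $E(\eta,k,c)\in G(F)$.

\emph{The kernel.} The group $bP(X)$ acts trivially on $\pi_n(X)$. Conversely let $f\in\Mon(X)$ act trivially, and take a reduced filling $W$ with $\varphi$ surjective. Put $R\coloneqq\{w_x\mid x\in K\}$. This is a direct summand, because $V\rightarrow H_n(X)$ is onto and $H_n(X)$ is unimodular. By Lemma \ref{lem:T} we have $R\subset\ker\varphi$, and clearly $R^\perp=\varphi^{-1}(\Z/d)$. So $C\coloneqq R^\perp/R$ is a unimodular symmetric form on which $\varphi$ takes values in $\Z/d$. Choose $e\in C$ with
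\[s(e,v)\equiv\varphi(v)\bmod d\qquad\text{for all }v\in C .\]
If $d$ is odd, then $q$ vanishes on $\Z/d$ and $C$ is even. When such fillings are summed, we take the direct sum of the subgroups $R$, and by \eqref{eq:sum} the pairs $(C,e)$ add orthogonally.

Suppose that $s(e,e)=0$. Then the preimage in $R^\perp$ of the saturation of $\Z e$ is a reduction, and Proposition \ref{prop:surgery} gives $f\in bP(X)$. We achieve $s(e,e)=0$ by adding fillings of the identity.

Let $\widehat Z\rightarrow\CP^1$ be the total space of a Lefschetz pencil through $X$. Remove the part lying over a small open disc of regular values which has $X$ over its boundary. What remains is a reduced filling $W_1$ of the identity, and its map $\varphi$ is onto by Proposition \ref{prop:lefschetz}(2). For $W_1$ the group $R^\perp$ is the image of $H_{n+1}(W_1)$. On it $\varphi(v)\equiv\zeta\cdot v \bmod d$, where $\zeta\in H_{n+1}(\widehat Z)$ is the pullback of a middle-dimensional linear subspace of $Z$. Note that $\zeta\cdot\zeta=1$. The pair $(\widehat Z,W_1)$ has the exact sequence
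\[H_{n+1}(W_1)\rightarrow H_{n+1}(\widehat Z)\rightarrow H_{n-1}(X)\rightarrow H_n(W_1).\]
The last group is zero, since vanishing cycles generate $H_n(X)$. The middle map is intersection with a fiber, and it sends $\zeta$ to $d$ times a generator of $H_{n-1}(X)\cong\Z$. Hence $\zeta$ is congruent modulo $d$ to a class coming from $W_1$. Up to the sign $\kappa$ this class serves as the vector $e$ for $W_1$. Call it $e'$; then $s(e',e')\equiv\pm1\bmod d$.

If $d$ is even, $s(e',e')$ is a unit modulo $2d^2$. If $d$ is odd, it is a unit modulo $d^2$, and both $s(e,e)$ and $s(e',e')$ are even. So after adding copies of $W_1$ to $W$ we have $s(e,e)=2d^2j$ for some integer $j$. Finally take a connected sum with $S^{n+1}\times S^{n+1}$ in the interior. This adds to $C$ a hyperbolic plane on which $\varphi$ vanishes. Choose $h$ in this plane with $s(h,h)=-2j$, and replace $e$ by $e+dh$. Now $s(e,e)=0$, as required.
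\end{proof}

\begin{thebibliography}{KRW23}

\bibitem[AGV88]{AGV88} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \emph{Singularities of differentiable maps, Vol.~II}, Birkh\"auser, 1988.

\bibitem[Bea86]{Bea86} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986, 8--18.

\bibitem[Cer70]{Cer70} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970), 5--173.

\bibitem[Don00]{Don00} S. K. Donaldson, \emph{Polynomials, vanishing cycles and Floer homology}, Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000, 55--64.

\bibitem[Ebe84]{Ebe84} W. Ebeling, \emph{An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. \textbf{77} (1984), 85--99.

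\bibitem[Hai23]{Hai23} R. Hain, \emph{Mapping class groups of simply connected K\"ahler manifolds}, arXiv preprint, 2023.

\bibitem[Hit74]{Hit74} N. Hitchin, \emph{Harmonic spinors}, Adv. Math. \textbf{14} (1974), 1--55.

\bibitem[Jan83]{Jan83} W. A. M. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. \textbf{266} (1983), 115--133.

\bibitem[Jin26]{Jin26} H. Jin, \emph{Mapping class groups of simply connected closed spin 5-manifolds with no 2- and 3-torsion in homology}, arXiv:2608.26698.

\bibitem[KM63]{KM63} M. A. Kervaire and J. W. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem[Kre99]{Kre99} M. Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149} (1999), 707--754.

\bibitem[KRW23]{KRW23} A. Keating and O. Randal-Williams, \emph{On the order of Dehn twists}, New York J. Math. \textbf{29} (2023).

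\bibitem[KS25]{KS25} M. Kreck and Y. Su, \emph{Mapping class groups of simply connected 6-manifolds which resemble complete intersections}, Amer. J. Math. \textbf{147} (2025).

\bibitem[Lam81]{Lam81} K. Lamotke, \emph{The topology of complex projective varieties after S. Lefschetz}, Topology \textbf{20} (1981), 15--51.

\bibitem[Qui79]{Qui79} F. Quinn, \emph{Open book decompositions, and the bordism of automorphisms}, Topology \textbf{18} (1979), 55--73.

\bibitem[RW25]{RW25} O. Randal-Williams, \emph{Monodromy and mapping class groups of 3-dimensional hypersurfaces}, Math. Ann. \textbf{391} (2025).

\bibitem[Sal19]{Sal19} N. Salter, \emph{Monodromy and vanishing cycles in toric surfaces}, Invent. Math. \textbf{216} (2019), 153--213.

\bibitem[Waj80]{Waj80} B. Wajnryb, \emph{On the monodromy group of plane curve singularities}, Math. Ann. \textbf{246} (1980), 141--154.

\bibitem[Wal99]{Wal99} C. T. C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

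\end{thebibliography}

\end{document}
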